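\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Haus}{\mathcal{H}}

\theoremstyle{plain}
\newtheorem*{NTEO}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{lemma}[Teo]{Lemma}
\newtheorem{prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\newtheorem{Def}[Teo]{Definition}
\numberwithin{equation}{section}

\title[The quadruple bubble problem for arbitrary areas]{The quadruple bubble problem in the plane and on the sphere: the case of arbitrary areas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the unique least-perimeter way to enclose and separate four arbitrary areas in $\R^2$, and to divide $\Sp^2$ into five arbitrary areas. All chambers are connected, and the two smallest are the only ones that do not touch.
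\end{abstract}

\maketitle

\noindent{\sc MSC (2020): 49Q05, 49Q10, 49Q20, 52A40, 53A10.}

\section{Introduction}

Given $k$ volumes, the $k$-bubble problem asks for $k$ disjoint chambers with these volumes whose walls have the least total area. For $k\le n+1$ there is a natural candidate in $\R^n$ and in $\Sp^n$, the standard $k$-bubble, in which every two chambers touch. Sullivan \cite[Problem 2]{SM} conjectured that it is the only minimizer. In dimension two, the case $k=2$ is due to Foisy-Alfaro-Brock-Hodges-Zimba \cite{FABHZ} and Masters \cite{Mas}, and the case $k=3$ to Wichiramala \cite{Wi} and Lawlor \cite{La}. Hutchings-Morgan-Ritor\'e-Ros \cite{HMRR} treated two bubbles in $\R^3$, and Milman-Neeman \cite{MN} all $k\le\min\{4,n\}$. De Rosa-Tione \cite{DT} classified the critical points with convex chambers for two bubbles in $\R^n$ and three in $\R^3$, and pointed to $k\ge4$ as the next step. Proofs of the whole conjecture have just been given by Wang \cite{W1}, by Lu-Wang-Xia-Zhang \cite{LWXZ} and in \cite{Cr}.
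\\
\\
Much less is known for $k\ge n+2$. No standard $k$-bubble exists in this range, and it becomes part of the problem to decide which chambers touch. Even the following statement, raised by Heppes and known in the plane as the soap bubble conjecture, is open.

\begin{conjecture}[{\cite[Problem 5]{SM}, \cite[Conjecture 2.11]{PTa}}]
Every chamber of a minimizing cluster is connected.
\end{conjecture}

\noindent
The known solutions with $k\ge n+2$ concern equal areas. Paolini-Tamagnini \cite{PTa} and Paolini-Tortorelli \cite{PTo} found the minimizer for four equal areas in $\R^2$, and Hales \cite{Ha} for twelve equal areas covering $\Sp^2$. As far as we know, no case with $k\ge n+2$ and $n\ge 2$ has been solved for all volumes.
\\
\\
In this paper we solve the first such case, $k=4$ and $n=2$. We count the exterior as a chamber $E_0$. The precise statement is Theorem \ref{main}.

\begin{NTEO}
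Let $v_0\ge v_1\ge v_2\ge v_3\ge v_4>0$, where $v_0=\infty$ in $\R^2$ and $\sum_iv_i=4\pi$ in $\Sp^2$. Then:
\begin{itemize}
\item there is exactly one minimizing cluster $(E_0,\dots,E_4)$ with these areas, up to isometries and exchanges of chambers of equal area;
\item its five chambers are connected;
\item it is obtained from a standard double bubble by inserting a curvilinear triangle at each of the two vertices, and these triangles are the two smallest chambers $E_3$ and $E_4$;
\item its perimeter and its pressures are the minimum value and the minimum point of an explicit convex function.
\end{itemize}
\end{NTEO}

In particular, the conjecture above holds for four bubbles in $\R^2$ and in $\Sp^2$. The least perimeter also turns out to be a concave function of the areas, which answers another question of Heppes \cite[Problem 4]{SM} in this case. The proof does not use the known results for fewer bubbles or for equal areas. It does use dimension two in an essential way, and we make no claim about $k=n+2$ for $n\ge3$, or about five or more bubbles.
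\\
\\
Let us describe the argument. The chambers of the minimizer are in general not convex, but convexity appears in an auxiliary space. If $K\in\{0,1\}$ is the ambient curvature, consider on $\R^3$ the measure
\[
d\mu=3\,(K+|z|^2)^{-5/2}\,dz.
\]
We show that the areas of the candidate's chambers are the $\mu$-measures of five convex polyhedra. The normals of their facets are fixed, and the pressures only translate the facets. This has three consequences. The perimeter $J(v)$ of the candidate is concave in $v$. A reflection in $\R^3$ shows that the two chambers which do not touch must be the smallest ones. Finally, Borell's Brunn-Minkowski inequality for $\mu$ gives pressure estimates which are uniform over all ratios between the areas.

To prove connectedness, we compare the perimeter with $J$ over all clusters and all areas at once, and take a cluster for which the comparison is worst. If one of its chambers is disconnected, we give its smallest component to each of the other four chambers in turn. The four savings in length add up to the perimeter of the component. Our main estimate shows that the four changes in $J$ add up to less than the perimeter of a disk of the same area, which is a contradiction.

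Several ingredients come from earlier work. Letting the areas vary and reassigning a component is Lawlor's unification method \cite{La}, which Wang \cite{W2} adapted to three bubbles in the hyperbolic plane. Summing over the reassignments goes back to the component bounds of Hutchings \cite{Hu}. The insertion of triangles is the decoration lemma of Bolton-Weaire \cite{BW}, see also Moukarzel \cite{Mou}, and the description of interfaces by Lorentzian vectors follows \cite{MN}. The function $J$ is built from a semi-discrete transport problem. Problems of this kind are central in \cite{W1,LWXZ}, where the measure is uniform on the sphere and the sites vary with the volumes. Here the sites are fixed, and this is what makes Borell's inequality applicable.
\\
\\
Section \ref{s:not} contains the notation and the definition of $J$. In Section \ref{s:pre} we describe the stationary clusters that can occur and study $J$. The main theorem is proved in Section \ref{s:main}. Appendix \ref{app} contains an elementary computation on regular triangles.

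\section{Notation}\label{s:not}

\subsection{Basic notation}
Throughout, $M=\R^2$ if $K=0$, and $M$ is the unit sphere $\Sp^2$ if $K=1$. We set $\hat M=\R^2\cup\{\infty\}$ in the first case and $\hat M=\Sp^2$ in the second. Lines count as circles, and M\"obius maps may reverse orientation. The curvature of the boundary of a set is signed so that it is positive for small disks. A disk of area $a$ has perimeter
\[
D(a):=\sqrt{a(4\pi-Ka)}
\]
and boundary curvature $D'(a)\le\sqrt{\pi/a}$. The function $D$ is concave, and $D(2a)\le\sqrt2\,D(a)$. By the isoperimetric inequality, every set of area $a$ has perimeter at least $D(a)$.

\subsection{Clusters and nets}
A \emph{cluster} $\E=(E_0,\dots,E_4)$ is a partition of $M$ into sets of finite perimeter, called chambers, considered up to null sets. Chambers may be empty. If $K=0$, we require $E_1,\dots,E_4$ to have finite area. We write
\[
P(\E):=\frac12\sum_{i=0}^4P(E_i),\qquad v(\E):=(|E_0|,\dots,|E_4|).
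\]
The set of area vectors is denoted by $\V$. It is $\{\infty\}\times[0,\infty)^4$ if $K=0$, and a closed simplex if $K=1$. The vectors with positive entries form $\V_+$. A cluster is \emph{minimizing} if it has the least perimeter among the clusters with the same areas.

A \emph{net} is a finite graph embedded in $M$, possibly containing circles without vertices, with the following properties. Its edges are arcs of circles which meet in threes at $120$ degrees. Each face, that is, each component of the complement, carries a number called its \emph{pressure}. The curvature of the boundary of a face along an edge is its pressure minus the pressure on the other side. If $K=0$, the unbounded face has pressure zero.

\subsection{The comparison function}
For each two-element set $\beta\subset\{0,\dots,4\}$ we fix distinct points $e_0=0,e_1,\dots,e_4\in\R^3$, called \emph{sites}, such that
\[
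|e_i-e_j|=1\qquad\text{whenever }i\ne j\text{ and }\{i,j\}\neq\beta .
\]
They are the vertices of two regular tetrahedra glued along a face. The two sites indexed by $\beta$ are at distance $\sqrt{8/3}$, and their midpoint is the barycenter of the other three.

If $K=1$, every $\kappa=(\kappa_0,\dots,\kappa_4)\in\R^5$ is called \emph{admissible}. If $K=0$, we require $\kappa_0=0$ and $\kappa_1,\dots,\kappa_4>0$, and we use the convention $0\cdot\infty=0$. Set
\[
h_i(z):=e_i\cdot z-\kappa_i,\qquad A_i(\kappa):=\{z\in\R^3: h_i(z)>h_j(z)\ \ \forall j\ne i\}.
\]
Each $A_i(\kappa)$ is an open convex polyhedron. It is nonempty because $e_i$ is a vertex of the convex hull of the sites. Let
\[
W(z):=(K+|z|^2)^{-3/2},\qquad d\mu:=3(K+|z|^2)^{-5/2}dz,\qquad\text{so that}\quad z\,d\mu=-\nabla W\,dz.
\]
For admissible $\kappa$ and $v\in\V$ we define
\begin{equation}\label{defJ}
\Phi_\beta(\kappa):=\int_{\R^3}\max_ih_i\,d\mu,\qquad
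J_\beta(v):=\inf_{\kappa}\big(\Phi_\beta(\kappa)+\kappa\cdot v\big),\qquad
J(v):=\min_\beta J_\beta(v).
\end{equation}
The integral is finite also for $K=0$, since the integrand then vanishes near the origin. If $K=1$, then $\mu(\R^3)=4\pi$, so adding a constant to all the $\kappa_i$ does not change $\Phi_\beta(\kappa)+\kappa\cdot v$.

Since $\mu$ is radial, $\Phi_\beta$ depends only on the means of $\max_ih_i$ over the spheres $\{|z|=r\}$. A rigid motion of the sites does not change these means. In particular, $J$ is a symmetric function of the finite entries of $v$.

\section{Minimizing clusters, stationarity and convexity}\label{s:pre}

We use the following existence and regularity theorem of Morgan \cite[Section 2]{Mo}. For the planar case see also \cite[Chapters 29--30]{Mag}.

\begin{Teo}\label{reg}
For every $v\in\V$ there is a minimizing cluster with areas $v$. The boundary of any minimizing cluster is a net. Each chamber is a union of faces, and the two sides of an edge belong to different chambers.
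\end{Teo}

\subsection{Geometric consequences of stationarity}
If a metric is multiplied by $\varphi^{-2}$, the curvature $\mathsf k$ of a boundary with outer unit normal $\nu$ becomes
\begin{equation}\label{conf}
\varphi\,\mathsf k-\partial_\nu\varphi .
\end{equation}
At a vertex of a net, the three cyclically oriented normals sum to zero, and so do the three curvatures. By \eqref{conf} this remains true after a conformal change of metric. Since $\Sp^2$ is simply connected, these vertex conditions are equivalent to the existence of pressures. Hence M\"obius maps $\hat M\to\Sp^2$ send nets to nets.

Consider a net in $\Sp^2$ and an edge between faces $X$ and $Y$. Let $\nu$ be its normal pointing out of $X$, and $\mathsf k$ its curvature. The vector $C=(\nu(x)-\mathsf kx,-\mathsf k)$ of Minkowski space $\R^{3,1}$ does not depend on the point $x$ of the edge. It has Lorentzian length one, and the edge lies on the circle $\{x:\langle C,(x,1)\rangle=0\}$. M\"obius maps act on these vectors as orthochronous Lorentz transformations. The three vectors at a vertex sum to zero, so there are vectors $C_X$, one for each face, such that
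\begin{equation}\label{pot}
C=C_X-C_Y\qquad\text{on every edge between $X$ and $Y$.}
\end{equation}

The next lemma is well known, see \cite[Section 2]{PTa}. We recall the proof in order to cover both values of $K$.

\begin{lemma}\label{slide}
The net of a minimizing cluster is connected, and two faces share at most one edge.
\end{lemma}

\begin{proof}
If the net is disconnected, take a Jordan curve which separates it. Move the part inside the curve by a path of isometries until it touches the rest.

If two faces $X,Y$ share two edges, these edges lie on the same oriented circle by \eqref{pot}. Take a Jordan curve which crosses each of them once and is otherwise contained in $X\cup Y$. Move the part of the net inside it by the one-parameter group of isometries preserving the circle. One of the two edges becomes shorter, and the other becomes longer by the same amount. The areas of $X$ and $Y$ do not change, because a Killing field has zero flux through a path whose endpoints lie on the same orbit. The other faces move rigidly or stay fixed. We stop when the graph first ceases to be embedded, which happens at the latest when the shrinking edge disappears.

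In both cases we end with a cluster with the same areas. If two arcs overlap, it has smaller perimeter, which is impossible. Otherwise it is minimizing and at least four arcs meet at some point, against Theorem \ref{reg}.
\end{proof}

\begin{Def}\label{defnets}
Let $e_i\in\R^3$, $i\in L$, be two, three or four points at mutual distance one. A net is \emph{standard} if its faces are the images, under a M\"obius map $\Sp^2\to\hat M$, of the sets
\begin{equation}\label{geod}
\{\omega\in\Sp^2: e_i\cdot\omega>e_j\cdot\omega\ \ \forall j\in L\setminus\{i\}\},\qquad i\in L .
\end{equation}
A \emph{prism of type $\beta$} is a connected net with five faces $E_0,\dots,E_4$ and nine edges, one between $E_i$ and $E_j$ for each pair $\{i,j\}\ne\beta$. If $K=0$, the unbounded face is $E_0$.
\end{Def}

The two faces of a prism indexed by $\beta$ are triangles, and the others are quadrilaterals. For $|L|=4$, each set in \eqref{geod} is congruent to the geodesic triangle $T_0\subset \Sp^2$ with angles of $120$ degrees.

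\begin{lemma}\label{tri}
Let $T$ be a face of a net, bounded by a Jordan curve made of three edges. Then there is a M\"obius map which sends $T$ to $T_0$, and sends the three edges leaving $T$ to great circle arcs pointing away from the center of $T_0$.
\end{lemma}

\begin{proof}
Let $X_0,X_1,X_2$ be the neighbors of $T$. By \eqref{pot}, the vectors $C_T,C_{X_0},C_{X_1},C_{X_2}$ are at mutual Lorentzian distance one. Their differences therefore span a spacelike hyperplane, which we may assume to be $\R^3\times\{0\}$. All six edges are then arcs of great circles. Along its $j$-th side, $T$ agrees locally with a hemisphere $H_j$, and $H_0\cap H_1\cap H_2$ is a copy of $T_0$.

The side of $T$ on $\partial H_0$ begins by entering the half circle $\partial H_0\cap H_1$ and ends by leaving the half circle $\partial H_0\cap H_2$. So it is either the intersection or the union of these half circles, and in both cases it contains the corresponding side of $T_0$. The same holds for the other sides. In the case of a union, a vertex of $T_0$ would be an interior point of one edge and would lie on another, which is impossible. Hence $T=T_0$. The directions of the outgoing edges are fixed by the angle condition.
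\end{proof}

By Lemma \ref{tri}, the three edges leaving $T$ can be prolonged inside $T$ until they meet at $120$ degrees. Removing the sides of $T$ then gives a net in which the remaining faces keep their pressures. We call this operation \emph{erasing} $T$.

\begin{Cor}\label{types}
Let $\E$ be a minimizing cluster whose chambers are connected. Then its net is empty, standard, or a prism. Moreover, erasing a bounded triangle of any prism gives a standard net.
\end{Cor}

\begin{proof}
By Lemma \ref{slide}, if the net is not empty and has no vertices, it is a circle. If it has vertices, its dual is a triangulation of the sphere without loops or multiple edges, with $N\in\{3,4,5\}$ vertices and $3N-6$ edges. For $N=5$ the net is a prism. For $N=3$, the vectors in \eqref{pot} form an equilateral triangle, so after a M\"obius map the edges are three half great circles. For $N=4$, apply Lemma \ref{tri} to one face. The three remaining edges must then end where they first meet, at the point opposite to the center of $T_0$. The same argument proves the last statement.
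\end{proof}

\subsection{Nets and convex cones}
If $\psi:\Sp^2\to\hat M$ is a M\"obius map, the metric of $M$ pulls back to
\begin{equation}\label{pull}
(\rho+y\cdot\omega)^{-2}g_{\Sp^2},\qquad \rho:=\sqrt{K+|y|^2},
\end{equation}
for some $y\in\R^3$. If $K=0$, then $y\ne0$ and $\psi(-y/|y|)=\infty$. Every such $y$ occurs, and it determines $\psi$ up to an isometry of $M$. For $U\subset\Sp^2$ we write $\hat U:=\{y+t\omega:t>0,\ \omega\in U\}$.

\begin{lemma}\label{cone}
For every Borel set $U\subset\Sp^2$ and every great circle arc $\gamma$,
\[
|\psi(U)|=\mu(\hat U),\qquad \Haus^1(\psi(\gamma))=\int_{\hat\gamma}W\,d\Haus^2 .
\]
If $|u|=1$, the image of the hemisphere $\{u\cdot\omega>0\}$ has boundary curvature $u\cdot y$.
\end{lemma}

\begin{proof}
Put $s=y\cdot\omega$, so that $K+|y+t\omega|^2=t^2+2st+\rho^2$. For $s>-\rho$ we have
\[
\int_0^\infty\frac{t\,dt}{(t^2+2st+\rho^2)^{3/2}}=\frac1{\rho+s},\qquad
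\int_0^\infty\frac{3t^2\,dt}{(t^2+2st+\rho^2)^{5/2}}=\frac1{(\rho+s)^2}.
\]
The first identity is elementary, and the second is its derivative in $s$. The right-hand sides are the length and area elements of \eqref{pull}. The last statement follows from \eqref{conf}.
\end{proof}

Let $f:\R^3\to\R$ be continuous, and equal to $\xi_r\cdot z-c_r$ on each piece $\Pi_r$ of a finite polyhedral decomposition. If $K=0$, assume that $f$ vanishes near the origin. Since $z\,d\mu=-\nabla W\,dz$ and $W=O(|z|^{-3})$, an integration by parts gives
\begin{equation}\label{parts}
\int f\,d\mu=\int W\,d(\Delta f)-\sum_rc_r\,\mu(\Pi_r).
\end{equation}

\begin{prop}\label{lower}
Let $\E$ be a cluster with connected chambers and areas $v$.
\begin{enumerate}[(i)]
\item If its boundary is empty or a standard net, then $P(\E)\ge J(v)$.
\item If its boundary is a prism of type $\beta$ with pressures $\kappa$, then $\kappa$ is admissible and
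\[
P(\E)\ge\Phi_\beta(\kappa)+\kappa\cdot v\ge J(v).
\]
Moreover, $\beta$ and $\kappa$ determine the prism up to an isometry.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $L$ be the set of labels of the nonempty chambers, and choose $\beta\not\subset L$. If the net is standard, we use the sites $e_i$, $i\in L$, in Definition \ref{defnets}. By Lemma \ref{cone},
\begin{equation}\label{vertex}
(e_i-e_j)\cdot y=\kappa_i-\kappa_j,\qquad\forall i,j\in L .
\end{equation}
Hence the cones over the sets \eqref{geod} are the regions on which $f_L:=\max_{i\in L}h_i$ is affine. If $K=0$, then $f_L=h_0=0$ near the origin, because $\infty$ lies in the face $E_0$. The measure $\Delta f_L$ is $\Haus^2$ restricted to the walls between the cones. Lemma \ref{cone} and \eqref{parts} give
\begin{equation}\label{stdformula}
P(\E)=\int f_L\,d\mu+\sum_{i\in L}\kappa_iv_i .
\end{equation}
This also holds for the empty net. To conclude, let $\kappa_j\to\infty$ for $j\notin L$ in \eqref{defJ}.

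(ii) Write $\beta=\{p,q\}$ with $q\ne0$, and set
\[
g:=\max_{j\notin\beta}h_j,\qquad B_q:=\{h_q>g\}.
\]
Erasing $E_q$ gives a standard net with labels $L=\{0,\dots,4\}\setminus\{q\}$, to which \eqref{stdformula} applies.

Now apply Lemma \ref{cone} to the M\"obius map given by Lemma \ref{tri}, placing $T_0$ at $\{\omega:(e_q-e_j)\cdot\omega>0\ \forall j\notin\beta\}$. As in \eqref{vertex}, the cone over $T_0$ is $B_q$. The cones over the three prolonged edges are the walls of $g$ inside $B_q$. If $K=0$, then $0\notin\overline{B_q}$, since $E_q$ is bounded.

Putting $E_q$ back adds its three sides and removes the prolonged edges. It also moves the area $\mu(B_q\cap\{g=h_j\})$ from label $j$ to label $q$, for each $j\notin\beta$. By \eqref{parts}, the resulting change in $P-\kappa\cdot v$ is $\int(h_q-g)_+\,d\mu$. Therefore
\begin{equation}\label{prismformula}
P(\E)=\int F\,d\mu+\kappa\cdot v,\qquad F:=g+(h_p-g)_++(h_q-g)_+\ge\max_ih_i .
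\end{equation}
If $K=0$, then $F$ vanishes near the origin, which forces $\kappa_1,\dots,\kappa_4>0$. This proves the inequality.

Finally, $\kappa$ determines $y$ through \eqref{vertex}, and hence determines the standard net up to an isometry. It also determines $B_q$, and hence the lengths of the prolonged edges. So the vertices of $E_q$ are determined, and its sides are fixed by their directions and curvatures.
\end{proof}

\begin{prop}\label{exist}
Let $\beta=\{3,4\}$, and let $\kappa$ be admissible with $\kappa_3,\kappa_4\ge\max\{\kappa_0,\kappa_1,\kappa_2\}$. Then there is a prism of type $\beta$ with pressures $\kappa$. Its areas, edge lengths and perimeter are
\[
v_i=\mu(A_i(\kappa)),\qquad \ell_{ij}=\int_{\partial A_i\cap\partial A_j}W\,d\Haus^2,\qquad P=\Phi_\beta(\kappa)+\kappa\cdot v .
\]
\end{prop}

\begin{proof}
Define $g$, $B_3$ and $B_4$ as above. We have $h_3+h_4\le\frac23(h_0+h_1+h_2)\le2g$, so $B_3\cap B_4=\emptyset$.

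For $q=3,4$, solving \eqref{vertex} gives a standard net with labels $0,1,2,q$ and the prescribed pressures. If $K=0$, the point $\infty$ lies in its face $E_0$ because $0\in A_0(\kappa)$. Erasing $E_q$ gives a standard net with three faces and pressures $\kappa_0,\kappa_1,\kappa_2$. Such a net is determined by its curvatures up to an isometry, and it has a reflection which exchanges its two vertices and preserves each face. So we may place $E_3$ and $E_4$ at different vertices of the same net $\Theta$.

We check that their closures are disjoint. An edge of $\Theta$ corresponds to a wall of $g$, and the parts of the edge covered by $E_3$ and $E_4$ correspond to the parts of the wall in $B_3$ and $B_4$. The latter are disjoint. They do not fill the wall, because $g$ grows and $h_3,h_4$ do not, relative to $h_0+h_1+h_2$, along a ray of the wall parallel to the triangle $e_0e_1e_2$. By Lemma \ref{cone}, an arc of positive length of each edge remains uncovered. Now send $\Theta$ to three meridians by a M\"obius map. By Lemma \ref{tri}, the vertices of each triangle lie on one parallel, and the triangle lies in the polar cap which this parallel bounds. The two caps are disjoint by what we have just shown.

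We have thus obtained a prism. The formulas for $v_i$ and $\ell_{ij}$ follow from Lemma \ref{cone}. The formula for $P$ follows from \eqref{prismformula}, where now $F=\max_ih_i$.
\end{proof}

\subsection{Properties of the comparison function}

\begin{lemma}\label{basic}
Fix $\beta$.
\begin{enumerate}[(i)]
\item Let $\kappa,\kappa'$ be admissible with $\kappa_0=\kappa_0'=0$. If $\mu(A_i(\kappa))\le\mu(A_i(\kappa'))$ for all $i\ne0$, then $\kappa_i\ge\kappa_i'$ for all $i$.
\item For $v\in\V_+$, the infimum defining $J_\beta(v)$ is attained at exactly one point $\kappa(v)$ with $\kappa_0(v)=0$. It is characterized by $\mu(A_i(\kappa(v)))=v_i$ for all $i$. Along a segment in $\V_+$, the derivative of $J_\beta$ is $\kappa(v)\cdot\dot v$ almost everywhere.
\item If $|e_i-e_j|=1$ and $v_i<\infty$, then $\kappa_i(v)-\kappa_j(v)\le D'(v_i)$.
\item $J_\beta$ and $J$ are concave and continuous on $\V$. If $K=0$, they are nondecreasing, homogeneous of degree $1/2$, and positive unless $v_1=\dots=v_4=0$.
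\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $U=\{i:\kappa_i<\kappa_i'\}$ is nonempty. Note that $0\notin U$. The function $\max_{i\in U}h_i-\max_{i\notin U}h_i$ takes both signs, and it increases by at least a positive constant when $\kappa'$ is replaced by $\kappa$. Hence $\sum_{i\in U}\mu(A_i(\kappa))>\sum_{i\in U}\mu(A_i(\kappa'))$, a contradiction.

(ii) The function $\Phi_\beta$ is convex and differentiable, with $\partial_i\Phi_\beta=-\mu(A_i)$. If $K=1$, then $\Phi_\beta\ge-4\pi\min_i\kappa_i$. If $K=0$, then $\Phi_\beta\ge\int(h_i)_+d\mu\ge\pi/\kappa_i$ for $i\ne0$. In both cases a minimum point exists, and it is unique by (i). The last statement holds because $\kappa(v)$ is a supergradient of the concave function $J_\beta$.

(iii) The set $A_i$ is contained in the half space $\{(e_i-e_j)\cdot z>\kappa_i-\kappa_j\}$. By Lemma \ref{cone}, its measure is the area of a disk with boundary curvature $\kappa_i-\kappa_j$. (If $K=0$ and $\kappa_i\le\kappa_j$, there is nothing to prove.) Since $D'$ is decreasing, the claim follows.

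(iv) By the bounds in (ii), $J_\beta\ge0$, and $J_\beta(v)\ge2\sqrt{\pi v_i}$ for $i\ne0$ if $K=0$. As an infimum of affine functions, $J_\beta$ is concave and upper semicontinuous. On a polyhedron this implies continuity, see \cite[Theorem 10.2]{Ro}. For $K=0$, monotonicity is clear, and homogeneity follows from $\Phi_\beta(t\kappa)=\Phi_\beta(\kappa)/t$.
\end{proof}

\begin{lemma}\label{reflect}
Let $j\notin\beta$, $i\ne j$ and $\kappa_i\le\kappa_j$. The reflection in the plane $\{h_i=h_j\}$ maps $A_j$ into $A_i$, and does not increase $|z|$ on $A_j$. If also $i\notin\beta$, it maps $\partial A_j\cap\partial A_r$ onto $\partial A_i\cap\partial A_r$ for all $r\ne i,j$. Moreover, for $v\in\V_+$,
\begin{equation}\label{order}
j\notin\beta\ \text{ and }\ v_i\le v_j\qquad\Longrightarrow\qquad\kappa_i(v)\ge\kappa_j(v).
\end{equation}
\end{lemma}

\begin{proof}
Let $u=e_i-e_j$, a unit vector, and $s=h_j(z)-h_i(z)$. The reflected point is $z'=z+2su$. We have $h_i(z')-h_j(z')=s$ and, for $r\ne i,j$,
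\[
h_i(z')-h_r(z')=h_j(z)-h_r(z)+s\big(|e_i-e_r|^2-1\big).
\]
The last bracket is nonnegative, and it vanishes if $i\notin\beta$. Furthermore $|z'|^2-|z|^2=4s(\kappa_i-\kappa_j)$. This proves the statements about the reflection. It also shows that $\kappa_i<\kappa_j$ implies $\mu(A_i)>\mu(A_j)$, which is \eqref{order}.
\end{proof}

\begin{prop}\label{smallest}
Let $v\in\V_+$. Then $J_\beta(v)=J(v)$ if and only if $v_i\le v_j$ for all $i\in\beta$ and $j\notin\beta$.
\end{prop}

\begin{proof}
By symmetry, all pairs $\beta$ with this property give the same value. So it suffices to take $\beta=\{i,q\}$ and $j\notin\beta$ with $v_i>v_j$, and to show that $J_{\beta'}(v)<J_\beta(v)$ for $\beta'=\{j,q\}$. Up to a rigid motion, the sites of $\beta'$ are those of $\beta$ with $e_i$ and $e_j$ exchanged. Let $\kappa$ be the minimum point for $J_\beta(v)$.
\\
\\
\fbox{\emph{Case 1: $\kappa_i\ge\kappa_j$.}} Here $v_i<\infty$, and the vector $\tilde\kappa$ obtained by exchanging $\kappa_i$ and $\kappa_j$ is admissible. We have
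\[
\Phi_{\beta'}(\tilde\kappa)+\tilde\kappa\cdot v=J_\beta(v)-(\kappa_i-\kappa_j)(v_i-v_j)\le J_\beta(v).
\]
For $\beta'$ and $\tilde\kappa$, the polyhedron with label $j$ has measure $v_i\ne v_j$. So $\tilde\kappa$ is not a minimum point, and $J_{\beta'}(v)<J_\beta(v)$.
\\
\\
\fbox{\emph{Case 2: $\kappa_i<\kappa_j$.}} We show that $\Phi_{\beta'}(\kappa)<\Phi_\beta(\kappa)$ by comparing spherical means. Translate the sites so that $e_i=-e_j=u/2$, and let $R$ be the reflection in $u^\perp$. It exchanges $e_i$ and $e_j$ and fixes the two sites other than $e_i,e_j,e_q$. Moreover $e_q\cdot u=-5/6$. With $G=\max_{r\ne q}h_r$, the integrands for $\beta$ and $\beta'$ are $\max\{G,h_q\}$ and $\max\{G\circ R,h_q\}$.

On $\{u\cdot z>0\}$ we have $G\ge G\circ R$ and $h_q\le h_q\circ R$. Hence
\[
\max\{G,h_q\}+\max\{G\circ R,h_q\circ R\}\ \ge\ \max\{G\circ R,h_q\}+\max\{G,h_q\circ R\}.
\]
Near $z=tu$ with $t$ large we have $h_q<G\circ R<G<h_q\circ R$, and the inequality is strict.
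\end{proof}

Combining \eqref{order} with Propositions \ref{exist} and \ref{smallest}, we obtain the candidate.

\begin{Cor}\label{cand}
Let $v\in\V_+$ satisfy $v_3,v_4\le\min\{v_0,v_1,v_2\}$, and let $\beta=\{3,4\}$. The prism of type $\beta$ with pressures $\kappa(v)$ exists, and has areas $v$ and perimeter $J(v)=J_\beta(v)$.
\end{Cor}

Our last tool is the following inequality of Borell \cite{Bo} and Brascamp-Lieb \cite{BL}. If a measure $\mu$ on $\R^3$ has density $\phi^{-5}$ with $\phi$ positive and convex, then
\begin{equation}\label{borell}
\mu\big(\theta A+(1-\theta)B\big)^{-1/2}\le\theta\,\mu(A)^{-1/2}+(1-\theta)\,\mu(B)^{-1/2}
\end{equation}
for all nonempty open convex sets $A,B$ and all $\theta\in[0,1]$. The function $\sqrt{K+|z|^2}$ is convex, so \eqref{borell} holds for our measure when $K>0$. It holds for $K=0$ by monotone convergence. Since the inequalities defining $A_i(\kappa)$ are linear in $(z,\kappa)$, it follows that
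\begin{equation}\label{convexity}
\kappa\mapsto\mu(A_i(\kappa))^{-1/2}\quad\text{is convex.}
\end{equation}

\begin{lemma}\label{apex}
Let $\beta=\{3,4\}$, $v\in\V_+$ and $\kappa=\kappa(v)$. Then $\tau:=\kappa_4-\frac13(\kappa_0+\kappa_1+\kappa_2)$ satisfies
\[
\tau\le0.84\,v_4^{-1/2},\qquad\text{and, if $K=1$, also}\qquad\tau\le1.113\,v_4^{-1/2}-0.515 .
\]
\end{lemma}

\begin{proof}
Let $B(t_0,t_1,t_2):=\{z:(e_4-e_j)\cdot z>t_j,\ j=0,1,2\}$. Its measure is symmetric in $(t_0,t_1,t_2)$. By \eqref{borell}, it does not decrease when the $t_j$ are replaced by their mean. Since $A_4\subset B(\kappa_4-\kappa_0,\kappa_4-\kappa_1,\kappa_4-\kappa_2)$, we get
\[
v_4\le V(\tau),\qquad V(t):=\mu(B(t,t,t)).
\]
The conclusion follows from Lemma \ref{regular} in the appendix.
\end{proof}

\section{The quadruple bubble: $k=4$}\label{s:main}

\begin{Teo}\label{main}
Every cluster $\E$ in $\R^2$ or $\Sp^2$ satisfies $P(\E)\ge J(v(\E))$. Let $v\in\V_+$ with $v_0\ge\dots\ge v_4$. Then the least perimeter of a cluster with areas $v$ is
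\[
J(v)=\min_\kappa\left\{\int_{\R^3}\max_{0\le i\le4}(e_i\cdot z-\kappa_i)\,\frac{3\,dz}{(K+|z|^2)^{5/2}}+\kappa\cdot v\right\},
\]
where the sites are those of $\beta=\{3,4\}$. Up to isometries and exchanges of chambers of equal area, the only minimizer is the prism of type $\{3,4\}$ with pressures $\kappa(v)$.
\end{Teo}

\begin{proof}
The proof rests on two claims, which we establish afterwards. Let $v\in\V$, fix a label $i$, and let $a$ be finite with $0<a\le v_i/2$. For $j\ne i$, let $v^j$ be obtained from $v$ by moving the area $a$ from entry $i$ to entry $j$, and put $T_j:=J(v)-J(v^j)$. The main estimate is
\begin{equation}\label{claim1}\tag{Claim 1}
S:=\sum_{j\ne i}T_j\le0.995\,D(a).
\end{equation}
Next we define constants $\lambda$ and $c$. If $K=0$, let $c=0$ and let $\lambda$ be the infimum of $P(\E)/J(v(\E))$ over the clusters with $J(v(\E))>0$. If $K=1$, let $\lambda=1$ and let $-c$ be the infimum of $P(\E)-J(v(\E))$. By Corollary \ref{cand}, $\lambda\le1$ and $c\ge0$. By definition,
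\begin{equation}\label{contact}
P(\E)\ge\lambda J(v(\E))-c\qquad\text{for every cluster }\E .
\end{equation}
We call $\E$ a \emph{contact cluster} if equality holds in \eqref{contact} and, in case $K=0$, $J(v(\E))>0$. We claim that
\begin{equation}\label{claim2}\tag{Claim 2}
\text{a contact cluster exists.}
\end{equation}

Let $\E$ be any contact cluster, with areas $v$. It is minimizing, so Theorem \ref{reg} applies. Suppose that some chamber $E_i$ is disconnected. Then it contains a face $X$ of finite area $a\le v_i/2$. For $j\ne i$, let $\ell_j\ge0$ be the total length of the edges between $X$ and $E_j$. Moving $X$ from $E_i$ to $E_j$ gives a cluster with areas $v^j$ and perimeter $P(\E)-\ell_j$. By \eqref{contact}, $\ell_j\le\lambda T_j$. Summing over $j$ and using \eqref{claim1},
\[
D(a)\le P(X)=\sum_{j\ne i}\ell_j\le\lambda S\le0.995\,D(a),
\]
which is absurd. So every contact cluster has connected chambers.

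By Corollary \ref{types} and Proposition \ref{lower}, a contact cluster therefore satisfies $P(\E)\ge J(v(\E))$. Together with \eqref{claim2}, this gives $\lambda=1$ and $c=0$, which is the first statement of the theorem. The formula for the least perimeter then follows from Corollary \ref{cand}.

In particular, every minimizer $\E$ with areas $v\in\V_+$ is a contact cluster. Hence it is a prism, of some type $\beta$ and with some pressures $\kappa$, and
\[
J(v)=P(\E)\ge\Phi_\beta(\kappa)+\kappa\cdot v\ge J_\beta(v)\ge J(v).
\]
By Proposition \ref{smallest}, $\beta=\{3,4\}$ after exchanging chambers of equal area. By Lemma \ref{basic}(ii), $\kappa=\kappa(v)$ once we normalize $\kappa_0=0$. Proposition \ref{lower}(ii) now gives uniqueness.
\end{proof}

\subsection{Proof of \ref{claim1}}
If $K=0$ and $i=0$, then $T_j\le0$ for all $j$, because $J$ is nondecreasing. So let $v_i<\infty$. As a function of $a$, the sum $S$ is convex, $D$ is concave, and both vanish at $0$. It is therefore enough to treat $a=v_i/2$. By continuity we may assume $v\in\V_+$. By the symmetry of $J$ we may also assume that
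\[
i=4,\qquad v_4=2a,\qquad v_0\ge v_1\ge v_2\ge v_3 .
\]
We will use the following consequence of the concavity and symmetry of $J$:
\begin{equation}\label{schur}
\text{$J$ does not decrease when two finite entries are moved closer together, keeping their sum.}
\end{equation}

\noindent
\fbox{\emph{Case 1: $v_2\le a$.}} By \eqref{schur}, $T_2\le0$ and $T_3\le0$. Let $j\in\{0,1\}$ and $\beta=\{2,3\}$. Proposition \ref{smallest} gives $J(v^j)=J_\beta(v^j)$. By Lemma \ref{basic}(ii) and (iii),
\[
T_j\le J_\beta(v)-J_\beta(v^j)\le\int_a^{2a}D'(s)\,ds\le(\sqrt2-1)D(a).
\]
Hence $S\le0.83\,D(a)$.
\\
\\
\fbox{\emph{Case 2: $v_2>a$.}} From now on $\beta=\{3,4\}$. By Proposition \ref{smallest}, $J=J_\beta$ at $v^0$, $v^1$ and $v^2$. We proceed in four steps.
\\
\\
\emph{Step 1: reduction to two pressures.} By \eqref{schur}, $T_3\le T_1$ and $T_3\le T_2$. Therefore
\begin{equation}\label{red}
S\le T_0+\frac32(T_1+T_2)=4T_0-\frac32\sum_{l=1}^2\big(J_\beta(v^l)-J_\beta(v^0)\big).
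\end{equation}
Write $\kappa:=\kappa(v^0)$. We have $\kappa_0=0$, and $\kappa_r\ge0$ for all $r$ by \eqref{order}. Along the segment from $v^0$ to $v$, the last area grows from $a$ to $2a$, while the areas with labels $1,2,3$ are fixed. By Lemma \ref{basic}(i), the pressures with labels $1$ and $2$ stay at most $\kappa_1$ and $\kappa_2$. We now integrate Lemma \ref{apex} along this segment and use $T_0\le J_\beta(v)-J_\beta(v^0)$. This gives
\begin{equation}\label{T0}
4T_0\le Q+\frac43a(\kappa_1+\kappa_2),
\end{equation}
where we may take
\begin{equation}\label{Q}
Q=2.784\sqrt a\qquad\text{or, if $K=1$,}\qquad Q=3.689\sqrt a-2.06\,a .
\end{equation}
For $l\in\{1,2\}$, let $v(t)$ be obtained from $v^0$ by moving the area $t$ from entry $0$ to entry $l$. Put $\delta_l(t):=\kappa_l(v(t))$. Since $v(a)=v^l$, we deduce from \eqref{red} and \eqref{T0} that
\begin{equation}\label{SX}
S\le Q+X_1+X_2,\qquad X_l:=\frac43a\kappa_l-\frac32\int_0^a\delta_l(t)\,dt .
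\end{equation}

\noindent
\emph{Step 2: the pressure $\delta_l$ decreases slowly.} Fix $l$ and set
\[
b:=v_l>a,\qquad m:=\frac{v_0+a+b}2,\qquad d:=m-b\ge\frac a2 .
\]
Thus $m=d=\infty$ if $K=0$. If $K=1$, the entries $0$ and $l$ of $v(d)$ are both equal to $m$. We show that, for finite $t\in[0,d]$,
\begin{equation}\label{slow}
\delta_l(t)\ge\theta(t)\,\kappa_l,\qquad\theta(t):=\frac{(b+t)^{-1/2}-m^{-1/2}}{b^{-1/2}-m^{-1/2}} .
\end{equation}
If $K=1$, let $\kappa^*=\kappa(v(d))$, so that $\kappa_l^*=0$ by \eqref{order}. If $K=0$, let $\kappa^*=0$. Put $\kappa'=\theta(t)\kappa+(1-\theta(t))\kappa^*$. Then
\[
\mu(A_l(\kappa'))\ge b+t,\qquad\mu(A_r(\kappa'))\ge v^0_r\quad\text{for }r\ne0,l .
\]
For $K=1$ this is \eqref{convexity}. For $K=0$ it follows from $\mu(A_r(\theta\kappa))=\theta^{-2}\mu(A_r(\kappa))$. Lemma \ref{basic}(i) now gives $\delta_l(t)\ge\kappa_l'$, which is \eqref{slow}.

Suppose that $d\ge a$. Set
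\[
\vartheta:=1-\frac1a\int_0^a\sqrt{\frac b{b+t}}\,dt=\frac a{(\sqrt{a+b}+\sqrt b)^2}\le3-2\sqrt2 .
\]
The mean of $\theta$ on $[0,a]$ is $1-\vartheta/(1-\sqrt{b/m})$. Moreover $0\le\kappa_l\le\sqrt{\pi/a}$ by Lemma \ref{basic}(iii). So \eqref{slow} gives
\begin{equation}\label{Xmain}
X_l\le a\kappa_l\Big(\frac32\vartheta-\frac16\Big)+\frac32a\vartheta\,\frac{\kappa_l\sqrt b}{\sqrt m-\sqrt b}
\le0.161\sqrt a+\frac32a\vartheta\,\frac{\kappa_l\sqrt b}{\sqrt m-\sqrt b}.
\end{equation}
If $K=0$, the last term is zero. Then \eqref{SX} gives
\[
S\le(2.784+0.322)\sqrt a<0.88\,D(a),
\]
and the planar case is complete.
\\
\\
\emph{Step 3: the bound on $X_l$ for $K=1$.} We first prove that
\begin{equation}\label{GB}
\kappa_l\le\frac{2d}{D(b)} .
\end{equation}
Consider the prism with areas $v^0$ given by Corollary \ref{cand}. Its faces $E_0$ and $E_l$ are quadrilaterals of areas $b+2d$ and $b$. The Gauss-Bonnet formula gives
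\[
b+2d-\sum_{r\ne0}\kappa_r\ell_{0r}=\frac{2\pi}3=b+\sum_{r\ne l}(\kappa_l-\kappa_r)\ell_{lr}.
\]
Equivalently,
\[
2d=\kappa_l\big(P(E_l)+\ell_{0l}\big)+\sum_{r\ne0,l}\kappa_r(\ell_{0r}-\ell_{lr}).
\]
By Proposition \ref{exist} and Lemma \ref{reflect}, $\ell_{0r}\ge\ell_{lr}$. Since $\kappa_r\ge0$ and $P(E_l)\ge D(b)$, we obtain \eqref{GB}.

Note that $m\le2\pi$ and $a<b\le2\pi-a/2$. If $d\ge a$, then \eqref{Xmain} and \eqref{GB} give
\[
X_l\le0.161\sqrt a+\frac{3a^2(\sqrt{2\pi}+\sqrt b)}{(\sqrt{a+b}+\sqrt b)^2\sqrt{4\pi-b}} .
\]
For $b\in[a,2\pi-a/2]$, the logarithmic derivative in $b$ of the last term is
\[
\frac1{2\sqrt b(\sqrt{2\pi}+\sqrt b)}+\frac1{2(4\pi-b)}-\frac1{\sqrt{b(a+b)}}\le\frac1{4b}+\frac1{2(a+b)}-\frac1{a+b}\le0 .
\]
So we may replace $b$ by $a$, and we find
\begin{equation}\label{far}
X_l\le0.161\sqrt a+0.515\,\frac{a(\sqrt{2\pi}+\sqrt a)}{\sqrt{4\pi-a}} .
\end{equation}

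Now let $d<a$. Exchanging the labels $0$ and $l$ shows that $\delta_l(2d-t)=-\delta_l(t)$. The function $\theta$ is decreasing, and its mean on $[0,d]$ is $\sqrt b/(\sqrt m+\sqrt b)$. This is at least $2/5$, because $m<2b$. Since $0\le2d-a\le d$, we get from \eqref{slow}
\[
\int_0^a\delta_l\,dt=\int_0^{2d-a}\delta_l\,dt\ge\frac25(2d-a)\kappa_l .
\]
We insert this in \eqref{SX}, use \eqref{GB} and $D(b)\ge D(a)$, and maximize in $d$:
\begin{equation}\label{near}
X_l\le\frac{2d}{D(a)}\Big(\frac{29}{15}a-\frac65d\Big)\le\frac{1.56\,a^2}{D(a)} .
\end{equation}

\noindent
\emph{Step 4: conclusion for $K=1$.} Put $x=\sqrt a$. Since $v_0,v_1,v_2>a$ and $v_4=2a$, we have $x^2<4\pi/5$. By \eqref{far} and \eqref{near}, $X_l\le x\,\Xi(x)$, where
\[
\Xi(x):=\max\left\{0.161+0.515\,\frac{x(\sqrt{2\pi}+x)}{\sqrt{4\pi-x^2}},\ \frac{1.56\,x^2}{\sqrt{4\pi-x^2}}\right\}.
\]
Both expressions are power series in $x$ with nonnegative coefficients, so $\Xi$ is increasing and convex. By \eqref{SX}, it remains to check that
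\begin{equation}\label{last}
\frac Qx+2\,\Xi(x)\le0.995\sqrt{4\pi-x^2}
\end{equation}
for one of the two choices in \eqref{Q}. Let $x_1=\sqrt{1/5}$ and $x_2=\sqrt{4\pi/5}$. Then $\Xi(x_1)<0.355$ and $\Xi(x_2)<1.24$. The right-hand side of \eqref{last} is concave and decreasing. It exceeds $3.498$ at $x_1$ and $3.15$ at $x_2$.

For $x\le x_1$ we take the first choice of $Q$. The left-hand side is then at most $2.784+0.71=3.494$. For $x_1\le x\le x_2$ we take the second choice. The left-hand side is then the convex function $3.689-2.06x+2\Xi(x)$, which is less than $3.48$ at $x_1$ and less than $2.91$ at $x_2$. This proves \eqref{last}, and with it \eqref{claim1}. \qed

\subsection{Proof of \ref{claim2}}
Take a sequence of clusters approaching the infimum. We may assume that each of them is minimizing for its own areas. If $K=0$, the ratio $P/J$ is invariant under dilations, so we may also assume $v_1+\dots+v_4=1$. In both cases the perimeters are bounded, because $J$ is bounded on the relevant compact set of areas.

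If $K=0$, the nets are connected by Lemma \ref{slide}. After translations they therefore lie in a fixed disk, and so do the chambers $E_1,\dots,E_4$. By compactness in $BV$, a subsequence converges in $L^1$ to a cluster, with convergence of the finite areas. The perimeter is lower semicontinuous and $J$ is continuous, so the limit attains the infimum. If $K=0$, the limit still has $v_1+\dots+v_4=1$, and hence $J>0$ at its areas. \qed

\appendix

\section{The area of a regular triangle}\label{app}

Here we prove the estimate used in Lemma \ref{apex}. By Lemma \ref{cone}, $V(t)=\mu(B(t,t,t))$ is the area of the regular triangle in $M$ with angles of $120$ degrees and sides of curvature $t$. If $K=0$ and $t\le0$, then $V(t)=\infty$.

\begin{lemma}\label{regular}
If $0<s\le V(t)$, then $t\le0.84\,s^{-1/2}$. If $K=1$, then also $t\le1.113\,s^{-1/2}-0.515$.
\end{lemma}

\begin{proof}
For the first bound we may assume $t>0$. If $K=0$, the triangle is a Reuleaux triangle of width $1/t$, so $V(t)=(\pi-\sqrt3)/(2t^2)$. If $K=1$, then $V(t)$ is smaller than this, because the density of $\mu$ is smaller. The first bound follows from $(\pi-\sqrt3)/2<0.84^2$.

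Let $K=1$ and $t=\cot r$ with $0<r<\pi/2$. Each side is an arc of a circle of radius $r$, and subtends an angle $2\alpha$ at its center. Consider the geodesic triangle formed by the center of the regular triangle, one of its vertices, and the center of the circle carrying an adjacent side. Its angles are $2\pi/3$, $\pi/6$ and $\alpha$, and the side opposite to the first angle has length $r$. The cosine rule for angles and the Gauss-Bonnet formula give
\[
\sqrt3\cos\alpha-\cos r\,\sin\alpha=1,\qquad V=\pi-6\alpha\cos r .
\]
At $t_0=1/\sqrt3$ we have $\cos r=1/2$ and $\sin\alpha=(6\sqrt3-2)/13$, so $\alpha=0.70175\ldots$. At this point $d\alpha/d(\cos r)=-\frac23\sin\alpha$ and $d(\cos r)/dt=\sin^3r=3\sqrt3/8$. Hence
\[
V(t_0)=\pi-3\alpha=1.0363\ldots,\qquad V'(t_0)=-\frac{3\sqrt3}8(6\alpha-2\sin\alpha)=-1.8962\ldots
\]
By \eqref{borell}, $V^{-1/2}$ is convex on $\R$, so it lies above its tangent at $t_0$. Therefore $s\le V(t)$ implies
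\[
t\le\frac{2V(t_0)^{3/2}}{|V'(t_0)|}\,s^{-1/2}-\left(\frac{2V(t_0)}{|V'(t_0)|}-t_0\right).
\]
The two constants are $1.112\ldots$ and $0.5156\ldots$, which proves the second bound.
\end{proof}

\end{document}
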